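# Euclidean guarantees on curved spaces: curvature-free optimal rates for nonconvex problems, and quasi-polynomial time for convex ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal Euclidean query complexities for finding stationary points hold on every complete Riemannian manifold, with no dependence on curvature. This answers a question of Criscitiello and Boumal. For Lipschitz third derivatives our first-order bound is $O(\varepsilon^{-5/3})$. It is new even in $\mathbb R^d$, where it closes the remaining logarithmic gap. We also minimize Lipschitz geodesically convex functions on Hadamard manifolds of bounded curvature in deterministic time quasi-polynomial in the dimension and $\log(1/\varepsilon)$.

## 1. Introduction

Xiao, Liu and Toh [1] ask whether unconstrained algorithms, together with their guarantees, can be carried over to a manifold $M=\{c(x)=0\}$. Their constraint dissolving function does this near $M$. The guarantees then depend on a penalty parameter and on the conditioning of $c$. We study how much must be lost in passing from $\mathbb R^d$ to a manifold.

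Throughout, $M$ is a complete $d$-dimensional Riemannian manifold and $f(x_0)-\inf f\le\Delta$. A point is *$\varepsilon$-stationary* if $|\operatorname{grad}f|\le\varepsilon$ there. We use the usual intrinsic smoothness conditions.

> **$(L_k)$** The function $f$ is $C^k$. Along every unit-speed geodesic, $\nabla^kf$ written in a parallel orthonormal frame is $L_k$-Lipschitz in the multilinear operator norm.

For smooth $f$ this says $\|\nabla^{k+1}f\|\le L_k$. Algorithms know the parameters, use exact real arithmetic, and can compute geodesics and parallel transport.

### Best previous results

**Nonconvex problems on $\mathbb R^d$.** Under $(L_1)$ and $(L_2)$, first-order methods need only $O(\Delta L_1^{1/2}L_2^{1/4}\varepsilon^{-7/4})$ queries [6, 7]. Under $(L_1)$ and $(L_3)$, the best bound was $O(\Delta L_1^{1/2}L_3^{1/6}\varepsilon^{-5/3}\log(L_1\Delta/\varepsilon^2))$ [4]; see also [11].

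Zhou [8] proved that both bounds, without the logarithm, are lower bounds for deterministic methods when $\varepsilon$ is small and $d$ is large. When $\Delta=L_1=\dots=L_p=1$, randomized methods need $\Omega(\varepsilon^{-7/4})$ queries for $p=2$ [9] and $\Omega_p(\varepsilon^{-5/3})$ for every $p\ge3$ [10]. Removing the logarithm is left open in [10].

With derivatives up to order $p$, the complexity under $(L_p)$ is $\Theta_p(\Delta L_p^{1/p}\varepsilon^{-(p+1)/p})$ [5, 12].

**Nonconvex problems on manifolds.** Gradient descent and cubic regularization [13] have curvature-free bounds. Acceleration is due to Criscitiello and Boumal [2]. They assume $|\sec|\le K$ and a bound on the derivative of the curvature tensor. For $\varepsilon$ below a curvature-dependent threshold, they obtain
$$O\big(\Delta L_1^{1/2}(L_2+L_1\sqrt K)^{1/4}\varepsilon^{-7/4}\log^6(1/\varepsilon)\big).$$
They ask whether the dependence on curvature is inescapable. Gutman and Lobo [14] obtain the exponent $(p+1)/p$ for methods of order $p$, with constants that involve derivatives of the retraction.

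**Geodesically convex (g-convex) problems.** The subgradient method takes order $\varepsilon^{-2}$ steps [15]. Rusciano's centerpoint method [16] uses polynomially many queries, but no efficient implementation is known. Criscitiello, Martínez-Rubio and Boumal [3] give an ellipsoid method for constant curvature. They pose the general case as an open problem and single out positive definite matrices. To my knowledge, no running time subexponential in $d+\log(1/\varepsilon)$ was known there.

### New results

Put $\bar r_p=(\varepsilon/L_p)^{1/p}$. In (a)–(c) below, $\varepsilon$ is small enough that $\varepsilon\le L_1\bar r_p$ and $\varepsilon\bar r_p\le\Delta$, with $p=2$ in (a), (b) and $p=3$ in (c).

**Theorem 1.** *On every complete Riemannian manifold the following hold, with absolute implied constants.*

*(a) Under $(L_1)$ and $(L_2)$, a deterministic momentum method finds an $\varepsilon$-stationary point with $O(\Delta L_1^{1/2}L_2^{1/4}\varepsilon^{-7/4})$ gradient queries.*

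*(b) A randomized variant, using values and gradients, also ensures $\operatorname{Hess}f\succeq-2\sqrt{L_2\varepsilon}$ with probability at least $1-\sigma$. Its cost is the bound in (a) times $\log\big(2dL_1\Delta/(\sigma\varepsilon^2)\big)$.*

*(c) Under $(L_1)$ and $(L_3)$, a deterministic method finds an $\varepsilon$-stationary point with $O(\Delta L_1^{1/2}L_3^{1/6}\varepsilon^{-5/3})$ value and gradient queries.*

*(d) Under $(L_p)$, an $\varepsilon$-stationary point can be found with $1+16\Delta L_p^{1/p}\varepsilon^{-(p+1)/p}$ queries of $(\nabla f,\dots,\nabla^pf)$.*

Since $\mathbb R^d$ is a complete manifold, the lower bounds above show that (a), (c) and (d) are optimal up to constants. In particular, take $\Delta=L_1=\dots=L_p=1$. The worst-case first-order complexity over all complete manifolds is then $\Theta(\varepsilon^{-7/4})$ for $p=2$ and $\Theta_p(\varepsilon^{-5/3})$ for $p\ge3$, with or without randomization. The same holds over Euclidean spaces.

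**Theorem 2.** *Let $M$ be a Hadamard manifold with $-K\le\sec\le0$. Let $f$ be g-convex and $\Lambda$-Lipschitz on the closed ball $X=B(x_0,R)$, and let $0<\varepsilon\le1/16$. A deterministic algorithm finds $x\in X$ with $f(x)-\min_Xf\le\varepsilon\Lambda R$ using*
$$(1+R\sqrt K)\,\big(d\log(1/\varepsilon)\big)^{O(\log\log(1/\varepsilon))}$$
*value and subgradient queries, evaluations of the Riemannian $\exp$ and $\log$, and arithmetic operations.*

For example, on $n\times n$ positive definite matrices with the affine-invariant metric, with $R=\operatorname{poly}(n)$ and $\varepsilon=2^{-\operatorname{poly}(n)}$, the cost is $n^{O(\log n)}$.

**Scope.** Theorem 2 falls short of the polynomial bound asked for in [3], which remains open. Theorem 1 counts queries to $f$. Parts (a)–(c) use $O(1)$ geometric operations per query, but in (d) the work between queries is not bounded. Unlike [1], we use geodesics. The constant in (c) is large and has not been optimized.

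## 2. Rolling

Pulling $f$ back to a tangent space introduces derivatives of the exponential map, and hence curvature. We instead roll $M$ along a Euclidean path. This is Cartan's development.

A *frame* at $x$ is a linear isometry $u:\mathbb R^d\to T_xM$. For $s\in\mathbb R^d$, let $u\oplus s$ be the parallel transport of $u$ along $t\mapsto\exp_x(t\,us)$, $0\le t\le1$. In general $(u\oplus s)\oplus w\ne u\oplus(s+w)$.

For the manifolds of [1], with $c$ smooth and $J$ its transposed Jacobian, $u\oplus s$ is the time-one solution of
$$\dot x=us,\qquad \dot u=-J(J^\top J)^{-1}\dot J^\top u .$$
This equation does not involve $f$. Those manifolds are closed in $\mathbb R^n$, hence complete, so Theorem 1 applies to them.

Let $T_k(u)$ be the $k$-linear form $\nabla^kf(x)[u\,\cdot,\dots,u\,\cdot]$ on $\mathbb R^d$. We order its arguments so that
$$\tfrac{d}{dt}T_k(u\oplus ts)=T_{k+1}(u\oplus ts)[s,\cdot\,].$$
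Write $f(u)=T_0(u)$. Write $g(u)$ for the vector $T_1(u)$ and $H(u)$ for the symmetric matrix $T_2(u)$. For $k\ge3$ curvature can make $T_k$ nonsymmetric, and we never permute its arguments. The notation $A=B\pm\xi$ means $\|A-B\|\le\xi$.

The next lemma is a Chen–Fliess expansion.

**Lemma 3.** *Assume $(L_p)$. Let $\omega:[0,\ell]\to\mathbb R^d$ be a unit-speed polygon with $\omega(0)=0$. Let $u_t$ be obtained from $u$ by applying $\oplus$ to the successive edges of $\omega|_{[0,t]}$. Then for $0\le k\le p$,*
$$T_k(u_\ell)=\sum_{j=0}^{p-k}\int_{0<t_1<\dots<t_j<\ell}T_{k+j}(u)[\dot\omega(t_1),\dots,\dot\omega(t_j),\cdot\,]\,dt\ \pm\ \frac{L_p\,\ell^{p-k+1}}{(p-k+1)!},$$
*where the term $j=0$ is $T_k(u)$.*

*Proof.* For $k=p$, apply $(L_p)$ on each edge. For $k<p$, write $T_k(u_\ell)=T_k(u)+\int_0^\ell T_{k+1}(u_t)[\dot\omega(t),\cdot\,]\,dt$ and insert the formula for $k+1$. ∎

Under $(L_2)$ this gives
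$$g(u_\ell)=g(u)+H(u)\,\omega(\ell)\pm L_2\ell^2/2.\tag{1}$$
Two polygons with the same endpoint may lead to different points of $M$. By (1), the gradients there are nevertheless nearly equal in the rolled frames.

We also need an algebraic fact about momentum without friction. From now on $L=L_1$.

**Lemma 4.** *Let $g_0,g_1,\dots$ be any vectors, and set*
$$v_0=0,\qquad v_{i+1}=v_i-g_i/(2L).\tag{2}$$
*Then $\sum_{i<N}g_i=-2Lv_N$. If $|v_k|\le|v_{k+1}|$, then*
$$\sum_{i=1}^k\tfrac12\langle g_{i-1}+g_i,v_i\rangle+\langle g_k,v_{k+1}\rangle+\tfrac L2|v_{k+1}|^2\le-\tfrac L2|v_{k+1}|^2 .$$

*Proof.* The first claim is immediate. Since $g_{i-1}+g_i=2L(v_{i-1}-v_{i+1})$, the sum telescopes to $-L\langle v_k,v_{k+1}\rangle$. The left side therefore equals $L\langle v_k,v_{k+1}\rangle-\frac{3L}2|v_{k+1}|^2$. Apply Cauchy–Schwarz. ∎

## 3. Lipschitz Hessians

### Proof of Theorem 1(a)

We roll a restarted heavy-ball method of the kind used in $\mathbb R^d$ by Li–Lin [6] and Marumo–Takeda [7]. Put
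$$\gamma=\sqrt{L_2\varepsilon}\le L,\qquad N=\big\lfloor(8L^2/\gamma^2)^{1/4}\big\rfloor\ge1,\qquad\beta=\frac{\varepsilon N}{4L}.$$
Then $L_2(N\beta)^2\le\varepsilon/2$, and so $L_2N\beta\le\gamma\le L$.

An *epoch* starts from a frame $u_0$. For $i=0,\dots,N-1$ it takes $g_i=g(u_i)$, computes $v_{i+1}$ by (2), and sets $u_{i+1}=u_i\oplus v_{i+1}$. As soon as $|v_{i+1}|>\beta$, a new epoch starts from $u_{i+1}$. If this never happens, the method outputs
$$\bar u=u_0\oplus\bar s,\qquad\text{where }\ \bar s=\frac1N\sum_{i<N}s_i,\quad s_i=v_1+\dots+v_i.$$

*The output is stationary.* In the last epoch, $u_0,\dots,u_{N-1}$ and $\bar u$ are all reached by polygons of length at most $N\beta$. The main term of (1) is affine in the endpoint. Hence
$$|g(\bar u)|\le\Big|\frac1N\sum_{i<N}g_i\Big|+L_2(N\beta)^2\le\frac{2L\beta}N+\frac\varepsilon2=\varepsilon .$$

*Every other epoch decreases $f$.* Suppose the restart occurs at $u_{k+1}$. The trapezoid rule along a geodesic gives
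$$f(u_i)-f(u_{i-1})=\tfrac12\langle g_{i-1}+g_i,v_i\rangle\pm L_2|v_i|^3/12\qquad(1\le i\le k).$$
By $(L_1)$, $f(u_{k+1})-f(u_k)\le\langle g_k,v_{k+1}\rangle+\frac L2|v_{k+1}|^2$. Lemma 4 now yields
$$f(u_{k+1})-f(u_0)\le-\frac{L\beta^2}2+\frac{L_2N\beta^3}{12}\le-\frac{L\beta^2}3=-\frac{\varepsilon^2N^2}{48L}.$$
So the method makes at most $N+48L\Delta/(\varepsilon^2N)$ queries. Since $N\asymp\sqrt{L\bar r_2/\varepsilon}$ and $\varepsilon\bar r_2\le\Delta$, this is the stated bound. ∎

### Proof of Theorem 1(b)

Before outputting $\bar u$, we test $H=H(u_0)$ for a negative eigenvalue by Chebyshev iteration, as in [17]. Let $A=(LI-H)/(L+\gamma/2)$. Eigenvalues of $H$ in $[-\gamma/2,L]$ become eigenvalues of $A$ in $[0,1]$. Those below $-\gamma$ become larger than $1+\gamma/(3L)$.

Let $w=\mathcal C_n(A)w_0$, where $\mathcal C_n$ is the Chebyshev polynomial and $w_0$ is uniform on the unit sphere. Suppose $\lambda_{\min}(H)<-\gamma$. With probability at least $1-\sigma'$, the component of $w_0$ along a fixed lowest eigenvector has size at least $\sigma'/\sqrt d$. Since $\mathcal C_n(1+a)\ge\frac12(1+\sqrt{2a})^n$, a degree
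$$n=O\big(\sqrt{L/\gamma}\,\log(2dL/(\gamma\sigma'))\big)$$
then gives $|w|^2\ge9L/\gamma$. The component of $w$ on eigenvalues $\ge-\gamma/2$ has norm at most $1$, so
$$H[w,w]\le-\tfrac\gamma2|w|^2+\tfrac32L\le-\tfrac\gamma3|w|^2 .$$

Compute $w$ by the three-term recurrence, replacing each product $Hv$ by $(g(u_0\oplus tv)-g(u_0))/t$. By (1) the error is at most $L_2t|v|^2/2$. If $t$ is small enough in terms of $n,L,L_2,\gamma$, the computed vector has Rayleigh quotient at most $-\gamma/4$. Rescale it to a vector $s$ of length $\bar r_2/2$. By Lemma 3,
$$\min_\pm f(u_0\oplus(\pm s))-f(u_0)\le\tfrac12H[s,s]+\tfrac16L_2|s|^3\le-\varepsilon\bar r_2/96 .$$

The algorithm evaluates these two values. If it sees this decrease, it starts a new epoch from the better point. Otherwise it outputs $\bar u$.

The values at the starts of epochs decrease, so there are at most $Q=1+96\Delta/(\varepsilon\bar r_2)$ tests. Take $\sigma'=\sigma/Q$. With probability at least $1-\sigma$, the last epoch has $H(u_0)\succeq-\gamma$. Then $H(\bar u)\succeq-\gamma-L_2N\beta\succeq-2\gamma$. The extra cost is $O(Q(N+n))$, as claimed. ∎

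## 4. Lipschitz third derivatives: proof of Theorem 1(c)

The method takes approximate Newton steps in geometrically shrinking balls. Each step corrects only the nonlinear error of the previous one. Seven function values per step either exhibit a large decrease or certify that this error is harmless. The costs form a geometric series, so no logarithm appears.

Cancelling cubic terms by symmetric evaluations goes back to [4]. Controlling third derivatives by the Hessian is in the spirit of [18], and the geometric schedule resembles that of [19].

### 4.1 Expansions

Write $g,H,T$ for $g(u),H(u),T_3(u)$. Lemma 3 with $p=3$ gives
$$\mathsf D(u,s):=\tfrac12\big(g(u\oplus s)-g(u\oplus(-s))\big)=Hs\pm L_3|s|^3/6,\tag{3}$$
$$\mathsf S(u,s):=\tfrac12\big(g(u\oplus s)+g(u\oplus(-s))\big)-g=\tfrac12T[s,s,\cdot\,]\pm L_3|s|^3/6,\tag{4}$$
$$H(u\oplus s)=H+T[s,\cdot,\cdot\,]\pm L_3|s|^2/2.\tag{5}$$
For a polygon with two edges it gives
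$$f\big((u\oplus\alpha s)\oplus\tau w\big)-f(u)=P(\alpha,\tau)\pm L_3(|\alpha s|+|\tau w|)^4/24,\tag{6}$$
where
$$\begin{aligned}P(\alpha,\tau)={}&\alpha\langle g,s\rangle+\tau\langle g,w\rangle+\tfrac{\alpha^2}2H[s,s]+\alpha\tau H[s,w]+\tfrac{\tau^2}2H[w,w]\\&+\tfrac{\alpha^3}6T[s,s,s]+\tfrac{\alpha^2\tau}2T[s,s,w]+\tfrac{\alpha\tau^2}2T[s,w,w]+\tfrac{\tau^3}6T[w,w,w].\end{aligned}$$
The term $T[s,s,w]$ has its arguments in the same order as in (4). This is why we evaluate $f$ along broken geodesics. A single geodesic sees only the symmetrization of $T$, which differs from $T$ by curvature terms.

### 4.2 A Euclidean subroutine

**Lemma 5.** *Let $q(s)=\langle b,s\rangle+\frac12H[s,s]$, with $b$ known, $H$ symmetric and $\|H\|\le L$. Let $0<e\le Lr$. Suppose $\nabla q$ can be evaluated on $|s|\le r$ with error at most $\xi=e/256$. Then $N=\lceil\sqrt{Lr/e}\,\rceil$ evaluations suffice to find $s$ with $|s|\le r$ and*
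$$|\nabla q(s)|\le e\qquad\text{or}\qquad q(s)\le-er/256 .$$

*Proof.* Let $\beta=r/(4N)$. From $N\le2\sqrt{Lr/e}$ we get $L\beta^2/2\ge er/128$ and $L\beta\ge e/8\ge2\xi$. If $|b|>2L\beta$, return $s=-\beta b/|b|$, for which $q(s)\le-\frac32L\beta^2$.

Otherwise run (2) with $g_0=b$, where $g_i$ is the computed gradient at $s_i=v_1+\dots+v_i$. If $|v_i|\le\beta$ for all $i\le N$, return the mean $\bar s$ of $s_0,\dots,s_{N-1}$. It satisfies $|\nabla q(\bar s)|\le2L\beta/N+\xi\le e$.

If not, stop at the first index with $|v_{k+1}|>\beta$ and return $s_{k+1}$. Here $1\le k<N$. We have $|g_{k-1}|=2L|v_{k-1}-v_k|\le4L\beta$. Hence $|g_k|\le5L\beta+2\xi\le6L\beta$ and $|v_{k+1}|\le4\beta$. Thus $\sum_{i\le k+1}|v_i|\le(N+3)\beta\le r$. The trapezoid rule is exact for $q$, so Lemma 4 gives $q(s_{k+1})\le-L\beta^2/2+\xi r\le-er/256$. ∎

### 4.3 The algorithm

Set
$$e=\varepsilon/4,\qquad\eta=2^{-74},\qquad r=(\eta e/L_3)^{1/3},\qquad E=er,$$
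$$e_k=2^{-k}e,\qquad r_k=4^{-k}r,\qquad E_k=e_kr_k=8^{-k}E,\qquad\lambda_k=2^{k+8}.$$
Note that $L_3r_k^3\le\eta e_k$.

If $Lr<e$, use gradient descent. Its cost $1+2L\Delta/\varepsilon^2$ is within the claimed bound, because $L\le\sqrt{Le/r}$. So assume $Lr\ge e$.

A *round* starts from a frame $u_0$, with $b_0=g(u_0)$ and $s_{-1}=0$. At levels $k=0,1,\dots$ it does the following.

1. If $Lr_k<e_k$, output $u_k$ and stop.
2. Apply Lemma 5 with parameters $(e_k,r_k)$ to $q_k(s)=\langle b_k,s\rangle+\frac12H(u_k)[s,s]$. Use $b_k+\mathsf D(u_k,s)$ as the gradient, which is accurate enough by (3). Call the result $s_k$.
3. Evaluate $f$ at $(u_k\oplus\alpha s_{k-1})\oplus\tau s_k$ for the seven pairs
$$(\alpha,\tau)=(0,\tfrac12),\ (0,-1),\ (0,\pm\lambda_k),\ (\pm\lambda_k,\tfrac12\lambda_k^2),\ (0,-\tfrac12\lambda_k^2).$$
If some value is at most $f(u_0)-E/1000$, start a new round from that frame.
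4. Otherwise set $u_{k+1}=u_k\oplus s_k$ and $b_{k+1}=\mathsf S(u_k,s_k)$.

**Cost.** Steps 2–4 run only while $Lr_k/e_k=2^{-k}Lr/e\ge1$, and then use $O(\sqrt{2^{-k}Lr/e})$ queries. So a round costs $O(\sqrt{Lr/e})$. There are at most $1+1000\Delta/E$ rounds, and $E\le\Delta$. The total is $O(\Delta L^{1/2}e^{-3/2}r^{-1/2})$, which is the bound in (c).

### 4.4 Correctness

Let $a_k=g(u_k)-b_k$. We claim that at every level reached in a round,
$$|a_k|\le4(e-e_k),\qquad f(u_k)\le f(u_0)+7(1-4^{-k})E,\qquad H(u_k)[s_{k-1},s_{k-1}]\le64E_k.\tag{7}$$
This implies the theorem. Indeed, at the output level $k\ge1$, and $(L_1)$ gives $|b_k|\le L|s_{k-1}|\le4Lr_k<4e_k$. Hence $|g(u_k)|\le4e=\varepsilon$.

Claim (7) is trivial for $k=0$. Assume it at level $k$, and suppose step 3 starts no new round. Write $\lambda=\lambda_k$, $s=s_{k-1}$ and $w=s_k$, and take $g,H,T,P$ at $u_k$.

Each of the seven polygons has length at most $4\lambda r_k+\lambda^2r_k/2\le\lambda^2r_k=2^{16}r$. So the error in (6) is at most $2^{64}\eta E/24\le E/24000$. Therefore, at all seven pairs,
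$$P\ge-8E,\qquad\text{and}\quad P\ge-E/960\ \text{ if }k=0.\tag{8}$$

**Step A: we show that $q_k(w)>-E_k/256$.** If $k=0$, then
$$q_0(w)=\tfrac83P(0,\tfrac12)+\tfrac13P(0,-1)\ge-E/320 .$$
If $k\ge1$, we use the identity
$$\tfrac12P\big(\lambda,\tfrac{\lambda^2}2\big)+\tfrac12P\big(-\lambda,\tfrac{\lambda^2}2\big)+P\big(0,-\tfrac{\lambda^2}2\big)=\tfrac{\lambda^2}2H[s,s]+\tfrac{\lambda^4}4\big(H[w,w]+T[s,s,w]\big).$$
Its left side is at least $-16E$. With (7) this gives
$$\tfrac12H[w,w]+\tfrac12T[s,s,w]\ge-\frac{32E}{\lambda^4}-\frac{64E_k}{\lambda^2}\ge-(2^{-27}+2^{-10})E_k .$$
Now apply (4) at $u_{k-1}$, and use $\|T-T_3(u_{k-1})\|\le L_3|s|$. This gives $b_k=\frac12T[s,s,\cdot\,]\pm L_3r_{k-1}^3$, where $L_3r_{k-1}^3\le64\eta e_k$. Hence
$$q_k(w)\ge-(2^{-27}+2^{-10}+64\eta)E_k>-E_k/256 .$$

**Step B: the first part of (7).** By Step A, Lemma 5 must have produced $|\nabla q_k(w)|\le e_k$. By the definitions and (3),
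$$a_{k+1}=g(u_k)+\mathsf D(u_k,w)=a_k+\nabla q_k(w)\pm e_k .$$
So $|a_{k+1}|\le4(e-e_k)+2e_k=4(e-e_{k+1})$.

**Step C: the other two parts.** Write $P(0,\tau)=c_1\tau+c_2\tau^2+c_3\tau^3$, and put $\nu=c_1+2c_2$. Then
$$|\nu|=|\langle a_k+\nabla q_k(w),w\rangle|\le4\cdot4^{-k}E,\qquad c_2=\langle\nabla q_k(w),w\rangle-q_k(w)\le2E_k .$$
Adding (8) at $(0,\lambda)$ and $(0,-\lambda)$ gives $c_2\ge-8E/\lambda^2$. Also
$$P(0,-\lambda)=-\lambda\nu+(\lambda^2+2\lambda)c_2-\lambda^3c_3\ge-8E,$$
so
$$c_3\le\frac{8E}{\lambda^3}+\frac{|\nu|}{\lambda^2}+\frac{4E_k}\lambda\le\frac{E_k}2 .$$
Finally, (6) and (5) give
$$f(u_{k+1})-f(u_k)\le\nu-c_2+c_3+\eta E_k\le5\cdot4^{-k}E\le7(4^{-k}-4^{-k-1})E,$$
$$H(u_{k+1})[w,w]\le2c_2+6c_3+\eta E_k\le8E_k=64E_{k+1}.$$
This proves (7) at level $k+1$. ∎

## 5. Higher-order oracles: proof of Theorem 1(d)

Let $r=(p!\,\varepsilon/(4L_p))^{1/p}$, so $r\ge\bar r_p/4$. Query $T_1,\dots,T_p$ at the current frame. For any polygon of length at most $r$, Lemma 3 gives a computable prediction $\hat g$ of the gradient at its end, with error at most $\varepsilon/4$.

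Extending the polygon by length $h$, within total length $r$, changes $\hat g$ by at most $h\sum_{j=1}^{p-1}\|T_{j+1}\|r^{j-1}$. Choose an integer $n$ so large that this is at most $\varepsilon/4$ for $h=r/n$.

Build a polygon edge by edge. If $|\hat g|\le3\varepsilon/4$, output the current endpoint, which is $\varepsilon$-stationary. Otherwise append the edge $-h\hat g/|\hat g|$. Along this edge the true gradient stays within $\varepsilon/2$ of $\hat g$, so $f$ decreases at rate at least $\varepsilon/4$.

After $n$ edges $f$ has dropped by at least $\varepsilon r/4$, and we query again. There are therefore at most $1+4\Delta/(\varepsilon r)$ queries. ∎

## 6. Convex problems: proof of Theorem 2

In normal coordinates on a ball of radius $\delta$, a subgradient cut is linear only up to an error of order $\delta^3$. This ruins the ellipsoid method once the target set is thinner than that error.

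Approximately minimizing over a ball of radius $2\delta^2$ gives a better cut, with a margin large enough to absorb the curvature. That minimization is the same problem on a smaller ball. Since the radius is essentially squared each time, the recursion has depth about $\log\log(1/\varepsilon)$.

Increase $K$ to $1/R^2$ if it is smaller, and rescale the metric. We may then assume $-1\le\sec\le0$ and $R\ge1$.

### 6.1 Three standard facts

Fix $x$, and write $Y=\log_xy$, $Z=\log_xz$, and so on. For $y,z\in B(x,\delta)$, Rauch's comparison theorem gives $|Y-Z|\le\operatorname{dist}(y,z)\le\frac{\sinh\delta}\delta|Y-Z|$. For $\delta\le1$ we have $(\sinh\delta/\delta)^2\le1+\delta^2/2$, so
$$|Y-Z|^2\le\operatorname{dist}(y,z)^2\le|Y-Z|^2+2\delta^4.\tag{9}$$
The left inequality holds for all $y,z\in M$.

Let $y_t$ be the point at fraction $t$ of the geodesic from $y$ to $z$. The CAT(0) inequality states that, for every $c\in M$,
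$$\operatorname{dist}(c,y_t)^2\le(1-t)\operatorname{dist}(c,y)^2+t\operatorname{dist}(c,z)^2-t(1-t)\operatorname{dist}(y,z)^2.\tag{10}$$
The distance to a ball $B$ is g-convex and $1$-Lipschitz. Its values and subgradients, and the nearest-point projection $\pi_B$, are computed from $\exp$ and $\log$.

The third fact is the Euclidean ellipsoid method [20], which we use as a black box.

**Lemma 6.** *Let $0<\mu<\delta$. There is a deterministic procedure that proposes points $C_i\in\mathbb R^d$ with $|C_i|\le\delta$ and receives a vector $n_i$ after each proposal. It halts after $O(d^2\log(2\delta/\mu))$ steps of $O(d^2)$ operations each. When it halts, for every $Z$ with $|Z|\le\delta$ there is an $i$ such that*
$$\langle n_i,Z-C_i\rangle\le\mu|n_i| .$$

*Proof.* Halt at once if $n_i=0$. Otherwise run the ellipsoid method (bisection if $d=1$) from $B(0,\delta)$, keeping the halfspace $\langle n_i,\cdot-C_i\rangle\ge0$. If a center lies outside $B(0,\delta)$, do not propose it, and cut with a halfspace containing that ball.

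If the conclusion fails for $Z$, then $B(Z,\mu)\cap B(0,\delta)$ survives all cuts. This set contains a ball of radius $\mu/2$. But each step multiplies the volume by at most $\exp(-1/(2d+2))$, a contradiction after the stated number of steps. ∎

### 6.2 The recursion

Fix a depth $m$. For $0\le j\le m$ let
$$\delta_j=2^{-2^j-1},\qquad\theta_j=34\cdot72^{\,m-j}\,\delta_j^2\,\delta_m .$$
Thus $\delta_0=1/4$ and $\delta_{j+1}=2\delta_j^2$.

We define procedures $\mathcal A_j(F,G,x)$, where $F:M\to\mathbb R$ is g-convex and $G$-Lipschitz. Write $\delta=\delta_j$ and $B=B(x,\delta)$. The procedure runs Lemma 6 in $T_xM$. For each proposal $C$ it sets $c=\exp_xC$ and computes a point $y$ and a *candidate*, as follows.

- **If $j=m$,** use $\mu=\delta^3$. Take a subgradient $g$ of $F$ at $c$. Set $y=\exp_c(-\delta g/|g|)$, or $y=c$ if $g=0$. The candidate is $c$.
- **If $j<m$,** use $\mu=\delta_{j+1}/8$. Set $y=\mathcal A_{j+1}(F',2G,c)$, where $F'=F+G\operatorname{dist}(\cdot,B)$. The candidate is $\pi_B(y)$.

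In both cases it answers the proposal with $n=Y-C$. At the end it returns the candidate with the smallest value of $F$.

**Proposition 7.** *The procedure $\mathcal A_j(F,G,x)$ returns a point of $B$ at which $F\le\min_BF+G\theta_j$.*

*Proof.* Let $z$ minimize $F$ on $B$. Call a candidate *bad* if its value exceeds $F(z)+G\theta_j$. By Lemma 6, it suffices to show that a bad candidate forces
$$\langle n,Z-C\rangle>\mu|n|.\tag{11}$$
We use downward induction on $j$.

*Case $j=m$.* If $c$ is bad, then $0<|g|\le G$. The subgradient inequality gives $\langle\log_cy,\log_cz\rangle>34\delta^4$. Applying (9) at $c$ with radius $2\delta$, we get
$$\operatorname{dist}(c,y)^2+\operatorname{dist}(c,z)^2-\operatorname{dist}(y,z)^2>68\delta^4-32\delta^4=36\delta^4 .$$
Now apply (9) at $x$, with radius $2\delta$ for the pair $c,y$ and radius $\delta$ for the pair $c,z$:
$$2\langle n,Z-C\rangle=|Y-C|^2+|Z-C|^2-|Y-Z|^2>(36-32-2)\delta^4=2\delta^4 .$$
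Since $|n|\le\operatorname{dist}(c,y)=\delta$, this gives (11).

*Case $j<m$.* Put $\rho=\delta_{j+1}=2\delta^2$ and $t=\rho^2/(36\delta^2)$. Then $t\theta_j=2\theta_{j+1}$. The function $F'$ is g-convex and $2G$-Lipschitz. By induction, $\operatorname{dist}(c,y)\le\rho$ and
$$F'(y)\le\min_{B(c,\rho)}F'+2G\theta_{j+1}.$$

We have $F'(y)\ge F(\pi_By)$ and $F'(z)=F(z)$. So if the candidate is bad, $F'(y)-F'(z)>G\theta_j$. Convexity along the geodesic from $y$ to $z$ then gives
$$F'(y_t)<F'(y)-tG\theta_j\le\min_{B(c,\rho)}F' .$$
Hence $\operatorname{dist}(c,y_t)>\rho$. Insert this and $\operatorname{dist}(c,y)\le\rho$ into (10), and divide by $t$:
$$\operatorname{dist}(c,z)^2-(1-t)\operatorname{dist}(y,z)^2>\rho^2 .$$
Since $\operatorname{dist}(y,z)\le3\delta$, we have $t\operatorname{dist}(y,z)^2\le\rho^2/4$. By (9),
$$2\langle n,Z-C\rangle-|n|^2=|Z-C|^2-|Z-Y|^2>\tfrac34\rho^2-2\delta^4=\tfrac14\rho^2 .$$
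Since $|n|\le\rho$ and $\mu=\rho/8$, this gives (11). ∎

At level $j$ we have $\log(2\delta/\mu)=O(2^j)$, so each call makes $O(d^22^j)$ steps. Each function in the recursion is the initial one plus at most $m$ distance penalties. One call of $\mathcal A_0$ therefore costs at most
$$\operatorname{poly}(d,m)\prod_{j=0}^mO(d^22^j)=(d\,2^m)^{O(m)}\qquad(m\ge1).\tag{12}$$

### 6.3 From small balls to $X$

First we replace $f$ by a function defined on all of $M$. Let $G=6\Lambda/\varepsilon$ and
$$h(x)=2\Lambda R+G\,(\operatorname{dist}(x,x_0)-R).$$
Define $F=\max\{f-f(x_0),h\}$ on $X$, and $F=h$ outside $X$.

On $X$ we have $|f-f(x_0)|\le\Lambda R$, so $F=h$ near $\partial X$. Thus $F$ is g-convex and $G$-Lipschitz locally, and hence globally. A value and subgradient of $F$ cost at most one query of $f$, made in the interior of $X$.

On $B(x_0,(1-\varepsilon/2)R)$ we have $h\le-\Lambda R$, so $F=f-f(x_0)$ there. Therefore
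$$F\ge f-f(x_0)\ \text{ on }X,\qquad\min_XF\le\min_Xf-f(x_0)+\varepsilon\Lambda R/2.\tag{13}$$

Next we use the reduction to small balls from [21, 3]. Iterate
$$x_{i+1}=\pi_X\Big(\mathcal A_0\big(F+G\operatorname{dist}(\cdot,X),\,2G,\,x_i\big)\Big),$$
and let $\Gamma_i=F(x_i)-\min_XF$. Then $\Gamma_0\le\Lambda R$.

The point at fraction $1/(8R)$ from $x_i$ to a minimizer of $F$ on $X$ lies in $X\cap B(x_i,1/4)$. Convexity and Proposition 7 give
$$\Gamma_{i+1}\le\Big(1-\frac1{8R}\Big)\Gamma_i+2G\theta_0 .$$
After $\lceil8R\ln(4/\varepsilon)\rceil$ iterations, $\Gamma_i\le\varepsilon\Lambda R/4+16RG\theta_0$. This is at most $\varepsilon\Lambda R/2$ provided $\theta_0\le\varepsilon^2/384$. By (13), we then have $f(x_i)-\min_Xf\le\varepsilon\Lambda R$.

Finally, $\theta_0\le2\cdot72^m\,2^{-2^m}$, so a depth $m=\log_2\log_2(1/\varepsilon)+O(1)$ suffices. Multiplying (12) by the number of iterations proves Theorem 2. ∎

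## References

1. N. Xiao, X. Liu, K.-C. Toh. Dissolving constraints for Riemannian optimization. arXiv:2203.10319.
2. C. Criscitiello, N. Boumal. An accelerated first-order method for non-convex optimization on manifolds. *Found. Comput. Math.*, 2023. arXiv:2008.02252.
3. C. Criscitiello, D. Martínez-Rubio, N. Boumal. Open problem: Polynomial linearly-convergent method for geodesically convex optimization? *COLT*, 2023. arXiv:2307.12743.
4. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. "Convex until proven guilty": Dimension-free acceleration of gradient descent on non-convex functions. *ICML*, 2017.
5. Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. *Math. Program.*, 2020.
6. H. Li, Z. Lin. Restarted nonconvex accelerated gradient descent: No more polylogarithmic factor in the $O(\epsilon^{-7/4})$ complexity. *JMLR*, 2023.
7. N. Marumo, A. Takeda. Universal heavy-ball method for nonconvex optimization under Hölder continuous Hessians. *Math. Program.*, 2025.
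8. D. Zhou. Sharp first-order lower bounds for higher-order smooth nonconvex optimization. arXiv:2606.05438.
9. H. Zhang, W. Wu, et al. Matching lower bounds for randomized first-order methods in Hessian-Lipschitz nonconvex optimization. arXiv:2610.00245.
10. H. Zhang, W. Wu, et al. Matching randomized first-order bounds for higher-order smooth nonconvex optimization. arXiv:2610.17074.
11. S. Xiong, S. Jerad, C. Cartis. A parameter-free first-order algorithm for non-convex optimization with $\tilde O(\epsilon^{-5/3})$ global rate. arXiv:2605.02127.
12. E. Birgin, J. Gardenghi, J. Martínez, S. Santos, Ph. Toint. Worst-case evaluation complexity for unconstrained nonlinear optimization using high-order regularized models. *Math. Program.*, 2017.
13. N. Agarwal, N. Boumal, B. Bullins, C. Cartis. Adaptive regularization with cubics on manifolds. *Math. Program.*, 2021.
14. D. H. Gutman, G. Lobo. An invitation to higher-order Riemannian optimization: Optimal and implementable methods. arXiv:2601.22126.
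15. H. Zhang, S. Sra. First-order methods for geodesically convex optimization. *COLT*, 2016.
16. A. Rusciano. A Riemannian corollary of Helly's theorem. arXiv:1804.10738.
17. Z. Allen-Zhu, Y. Li. Neon2: Finding local minima via first-order oracles. *NeurIPS*, 2018.
18. Yu. Nesterov. Implementable tensor methods in unconstrained convex optimization. *Math. Program.*, 2021.
19. Z. Allen-Zhu. How to make the gradients small stochastically. *NeurIPS*, 2018.
20. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
21. D. Martínez-Rubio. Global Riemannian acceleration in hyperbolic and spherical spaces. arXiv:2012.03618.
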